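\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\bx}{\mathbf x}
\newcommand{\be}{\mathbf e}
\newcommand{\bk}{\mathbf k}
\newcommand{\bV}{\mathbf V}
\newcommand{\Y}{\mathcal Y}
\newcommand{\T}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\title{Self-sustained oscillations of rimming flows\\
in the free-boundary Navier--Stokes equations}
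\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a liquid film on the inner wall of a steadily rotating horizontal
cylinder can oscillate spontaneously. The film is governed by the full
two-dimensional free-boundary Navier--Stokes equations with gravity and surface
tension. For thin films, large Laplace number and slow rotation, we determine the
long-time behavior of all solutions that start near a rigid rotation with a circular,
possibly strongly eccentric, free surface. The ratio $\ga$ of gravity to viscous drag
ranges over an arbitrarily large interval. Up to a threshold, all these solutions
converge to one steady flow. At the threshold a supercritical Hopf bifurcation takes
place. Beyond it there is exactly one periodic orbit, and it attracts all of these
solutions except those on the stable manifold of the steady flow. The limiting value
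of the threshold is an explicit algebraic number $\ga_*\approx0.773$.
\end{abstract}

\section{Introduction}

A liquid that partly fills a rotating horizontal cylinder is dragged along by the wall
and may cover it completely. Such rimming flows occur in paper drying and rotational
moulding. Experiments show many steady and oscillatory regimes, although the
driving does not depend on time; see the survey \cite{ST11}.

Since the works of Moffatt \cite{M77} and Pukhnachev \cite{P77}, the theory has relied
mostly on lubrication models. In the leading-order model smooth steady films are only
neutrally stable, so stability is decided by small corrections. Benilov, Kopteva and
O'Brien \cite{BKO05} found unstable modes in a model with hydrostatic pressure and
surface tension. Instabilities caused by inertia were predicted by asymptotic and
numerical methods in \cite{BO05,BL13}. For a film on the outer wall, Groh and Kelmanson
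\cite{GK14} obtained inertially induced cycles of a thin-film equation by formal
multiple-scale expansions.

The closest rigorous result is due to Karabash, Lienstromberg and Vel\'azquez
\cite{KLV24}. They proved that the model of \cite{BKO05} has a curve of Hopf
bifurcations for weak gravity. Their theorem is local, and it does not determine the
direction of the bifurcation or the stability of the cycles. Weak gravity in a
three-dimensional lubrication model is studied in \cite{JLLV26}. Because the onset of
oscillations depends on which corrections are retained, results on such models leave
open whether the equations of hydrodynamics have oscillating rimming flows.

The present paper answers this question for the free-boundary Navier--Stokes system
\begin{equation}\label{NS}
\begin{aligned}
&\La(\pa_tv+v\cdot\nabla v)=\dv\mathbb T(v,p)-g\bk,\qquad \dv v=0
   &&\text{in }\Omega(t),\\
&v=\om\bx^\perp &&\text{on }\{|\bx|=1+\ep\},\\
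&\mathbb T(v,p)\nu=\kappa\nu,\qquad V_\nu=v\cdot\nu &&\text{on }\Gamma(t).
\end{aligned}
\end{equation}
Here $\Omega(t)\subset\R^2$ is the region between the wall and a closed curve
$\Gamma(t)$, which encloses a passive gas core of area $\pi$. The unit normal $\nu$
points into the liquid, $V_\nu$ is the normal velocity, and $\kappa$ is the curvature,
equal to $1$ for a unit circle. The stress is $\mathbb T(v,p)=2\mathbb Dv-p\,\mathrm{Id}$,
where $\mathbb Dv$ is the symmetric gradient, and $\bk=(0,1)$. The units are such that
viscosity and surface tension equal $1$. Thus $\ep$ is the thickness of the concentric
film, and $\La$, $g$, $\om$ are the Laplace, Bond and capillary numbers. Our
bifurcation parameter is
\begin{equation}\label{gamma}
\ga=\frac{g\ep^2}{3\om}.
\end{equation}

For small $\ep>0$, large $\La$ and small $\om>0$, we obtain the following results.
\begin{itemize}
\item System \eqref{NS} undergoes a supercritical Hopf bifurcation at a value
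$\ga_c$ close to an explicit number $\ga_*$. No spectral hypothesis is assumed.
\item The cycles continue to arbitrarily large prescribed values of $\ga$. Away from
the threshold, the oscillation of the thickness is comparable to the thickness itself.
\item The cycle is unique and stable in a neighborhood of the family of eccentric
circular films, and we identify the limit of every solution in this neighborhood.
\end{itemize}
To our knowledge, no nonstationary periodic solution of \eqref{NS} with $g>0$ was known
before. Even in fixed domains, the hypotheses of the Hopf theorem have been verified
for few Navier--Stokes flows; see \cite{CI94,C24} and the computer-assisted proof
in \cite{AK21}.

The proof reduces \eqref{NS} exactly to a planar system for the center of the gas core.
Slow drift along a family of circles is familiar from thin-film models
\cite{HK03,PV20,JLLV26}. The treatment of manifolds of equilibria by maximal regularity
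follows the approach of \cite{PS16}. To leading order our planar system is reversible
and its orbits are closed. For $\ep\to0$ it has the form known from Sommerfeld's theory
of the journal bearing \cite{S04}. Inertia destroys the reversibility. We compute the
resulting Poincar\'e--Pontryagin--Melnikov function explicitly, and we show that it has
at most one zero for every $\ga>0$. Sections~\ref{s:slow}, \ref{s:thin} and
\ref{s:Hopf} contain the reduction, the limit $\ep\to0$ and the planar analysis.

\medskip
\textbf{Notation.}
We write $(b_1,b_2)^\perp=(-b_2,b_1)$, $\be=(\cos\theta,\sin\theta)$ and
$\av f=\frac1{2\pi}\int_0^{2\pi}f\dd\theta$. Let
$\T=\operatorname{span}\{1,\cos\theta,\sin\theta\}$. By $\Pi$ we denote the orthogonal
projection of $L^2(S^1)$ onto $\T^\perp$, and $H^s_\perp=\Pi H^s(S^1)$. The norm of
$H^s$ is $\|\cdot\|_s$.

\section{Main results of the paper}\label{s:main}

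We first introduce coordinates. A curve that encloses the area $\pi$ and is $C^1$-close
to a unit circle has a unique representation
\[
\Gamma=\{z+\rho(\theta)\be\},\qquad z=-\ep a,\qquad\rho=\sqrt{1+2\eta},\qquad\eta=\Pi\eta,
\]
with small $\eta$. We call $a=(x,y)$, $|a|<1$, the \emph{eccentricity}. Let
$1+\ep H_\ep(\theta;a)$ be the distance from $z$ to the wall in the direction $\be$.
The function $H_\ep$ is smooth up to $\ep=0$, where it equals
\[
H=1+a\cdot\be .
\]
For $\eta=0$ the liquid domain is denoted by $\Omega_a$. In general it is the image of
the annulus $\Omega_0=\{1<|\bx|<1+\ep\}$ under
\[
\Phi_{a,\eta}(r\be)=z+\bigl(1+(r-1)H_\ep+\bar\rho\bigr)\be ,
\]
where $\bar\rho$ is harmonic in $\Omega_0$, equals $\rho-1$ for $r=1$, and vanishes on
the wall. As in \cite{B84}, we pull back velocities by the Piola transform:
\[
u=v-\om\bx^\perp,\qquad w=(\det\nabla\Phi)(\nabla\Phi)^{-1}\,u\circ\Phi .
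\]
Let $\bV$ be the space of divergence-free $H^1$-fields that vanish on the wall, and let
$\mathbf H$ be its closure in $L^2$. Put
\[
\Y_0=\mathbf H\times H^{3/2}_\perp,\qquad
\Y_1=(\bV\cap H^2)\times H_\perp^{5/2},\qquad \Y=(\Y_0,\Y_1)_{2/3,3}.
\]
Then $\Y_1\subset\Y\subset H^{5/4}\times H^2$, and $\Y$ is the space of time traces of
\[
\mathbb E=W^{1,3}(0,T;\Y_0)\cap L^3(0,T;\Y_1)\subset C([0,T];\Y).
\]
A \emph{state} is a pair $U=(a,W)$ with $W=(w,\eta)\in\Y$. \emph{Solutions} are strong
solutions with $a\in C^1$ and $W\in\mathbb E$ on bounded time intervals.

The results involve the functions
\begin{equation}\label{I}
N=\sqrt{1-|a|^2},\qquad I(a;\ga)=N^{-5/2}\bigl(1-\tfrac52\ga xN\bigr)
\end{equation}
and the polynomial
\begin{equation}\label{poly}
\mathsf p(N)=45+24N-76N^2-48N^3-17N^4 .
\end{equation}
By Descartes' rule of signs, $\mathsf p$ has exactly one positive root
$N_*\approx0.722$, and this root is simple. We set
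\[
\ga_*=\frac{2\sqrt{1-N_*^2}}{N_*(3-N_*^2)}\approx0.773 .
\]
For the rest of the paper we fix arbitrary numbers $0<\ga_-<\ga_*<\ga_+$. We also fix
any $r_0<1$ so close to $1$ that $\{I\le1\}\subset\{|a|<r_0\}$ for all
$\ga\in[\ga_-,\ga_+]$.

\begin{theorem}\label{t:main}
There exist positive numbers $\ep_0$, $\La_0(\ep)$, $\om_0(\ep,\La)$ and
$\delta_0(\ep,\La)$ with the following property. Let $0<\ep<\ep_0$, $\La>\La_0$,
$0<\om<\om_0$, and put
\[
\mathcal U=\{(a,W):\ |a|<r_0,\ \|W\|_\Y<\delta_0\}.
\]
Then there is $\ga_c\in(\ga_-,\ga_+)$ such that, for all $\ga\in[\ga_-,\ga_+]$:
\begin{itemize}
\item[(i)] Every initial state in $\mathcal U$ gives a unique solution of \eqref{NS}
for all $t\ge0$. The set $\mathcal U$ contains exactly one steady state $U_\ga$.
\item[(ii)] If $\ga\le\ga_c$, then $U_\ga$ is stable and every solution starting in
$\mathcal U$ converges to it. The convergence is exponential if $\ga<\ga_c$.
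\item[(iii)] If $\ga>\ga_c$, then $U_\ga$ is unstable and $\mathcal U$ contains exactly
one nonstationary periodic orbit $\mathcal O_\ga$. This orbit is orbitally stable.
Every solution starting in $\mathcal U$ converges exponentially either to a periodic
solution on $\mathcal O_\ga$ or to $U_\ga$. For each $W(0)$, the latter happens for at
most one $a(0)$.
\item[(iv)] A supercritical Hopf bifurcation takes place at $\ga_c$. Namely, $U_\ga$
and $\mathcal O_\ga$ lie on an exponentially attracting two-dimensional invariant
manifold. The two eigenvalues of the linearization at $U_\ga$ along this manifold are
nonreal and cross the imaginary axis at $\ga_c$ with positive speed. The orbit
$\mathcal O_\ga$ depends continuously on $\ga$, and it shrinks to $U_{\ga_c}$ with
diameter comparable to $\sqrt{\ga-\ga_c}$ as $\ga\downarrow\ga_c$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t:limit}
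Let first $\om\to0$, then $\La\to\infty$, and then $\ep\to0$ (the inner limits of the
errors being upper limits). Then:
\begin{itemize}
\item[(i)] $\ga_c\to\ga_*$, and the frequency at onset, divided by $\om$, tends to
\[
\frac{\sqrt{2(3-3N_*^2+2N_*^4)}}{3-N_*^2}\approx0.803 .
\]
\item[(ii)] The eccentricity of $U_\ga$ tends to $(x_0,0)$, where $x_0\in(0,1)$ is the
unique solution of
\begin{equation}\label{x0}
x_0=\ga\sqrt{1-x_0^2}\,\bigl(1+\tfrac12x_0^2\bigr).
\end{equation}
\item[(iii)] For $\ga>\ga_*$, the curve traced by the eccentricity on $\mathcal O_\ga$
tends to a closed level curve $\{I=I_\ga\}$ that surrounds $(x_0,0)$. The level $I_\ga$
is the unique zero of the explicit integral \eqref{Mel}.
\end{itemize}
\end{theorem}

Both theorems are proved in Section~\ref{ss:proof}.

\begin{remark}
Theorem~\ref{t:main} concerns the exact system \eqref{NS} at fixed positive values of
all parameters. The bounds $\ep_0,\La_0,\om_0$ depend on $\ga_\pm$ and $r_0$, and we do
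not estimate them. Perturbations that depend on the axial variable are not considered.
\end{remark}

\section{The slow manifold of the free-boundary problem}\label{s:slow}

In this section $\ep>0$, $\La>0$ and $r_1\in(r_0,1)$ are arbitrary and fixed.

\subsection{The rimming flow as a dynamical system}

We absorb the gravitational and centrifugal potentials into the pressure. The momentum
equation and the stress condition then say that
\begin{multline}\label{weak}
\La\int_{\Omega(t)}\bigl(\pa_tu+(\om\bx^\perp+u)\cdot\nabla u+\om u^\perp\bigr)\cdot\vp
+\fa(u,\vp)\\
+\int_{\Gamma(t)}\bigl(\kappa-g\,\bx\cdot\bk+\tfrac12\La\om^2|\bx|^2\bigr)\vp\cdot\nu=0
\end{multline}
for all $\vp\in\bV(\Omega(t))$, where $\fa(u,\vp)=2\int\mathbb Du:\mathbb D\vp$.

The normal line element of $\Gamma$ is $(\rho\be-\rho_\theta\be^\perp)\dd\theta$, and
the flux of $u$ through it is $w\cdot\be\dd\theta$. So the kinematic condition reads
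\[
\eta_t+\om\eta_\theta+Z\cdot(\rho\be-\rho_\theta\be^\perp)=w\cdot\be,
\qquad Z=z_t-\om z^\perp .
\]
All terms have mean zero. For small $\eta$, the projection onto $\cos\theta$ and
$\sin\theta$ determines $Z$ as a smooth function $Z(W)$, linear in $w$. The kinematic
condition becomes
\begin{equation}\label{kin}
a_t=\om a^\perp-\ep^{-1}Z(W),\qquad
\eta_t=-\om\eta_\theta+\Pi\bigl(w\cdot\be-Z(W)\cdot(\rho\be-\rho_\theta\be^\perp)\bigr).
\end{equation}

It is convenient to let $a$ range over $\R^2$. Choose a smooth compactly supported map
$\varpi:\R^2\to\{|a|<1\}$ with $\varpi(a)=a$ for $|a|\le r_1$. Replace $\Phi_{a,\eta}$ by
$\Phi_{\varpi(a),\eta}$ in \eqref{weak}, and $a^\perp$ by $\varpi(a)^\perp$ in
\eqref{kin}. This \emph{modified system} coincides with \eqref{NS} as long as
$|a|\le r_1$. For $\om=g=0$, every state $(a,0)$ is an equilibrium.

\begin{proposition}\label{p:flow}
Let $T>0$ and $k\in\mathbb N$. If $a_0\in\R^2$ and $\|W_0\|_\Y+|\om|+|g|$ is small,
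then the modified system has a unique solution on $[0,T]$ with initial state
$(a_0,W_0)$. The map
\[
(a_0,W_0,\om,g)\mapsto(a-a_0,W)\in C^1([0,T];\R^2)\times\mathbb E
\]
is smooth and has bounded derivatives up to order $k$. If $T$ is large, then
$\|\pa W(T)/\pa W_0\|\le\frac15$ at all points $(a_0,0,0,0)$.
\end{proposition}

\begin{proof}
\emph{Step 1. The equations define a smooth map.}
We use the spaces $\mathbb G$, $\mathbb B$ and $\mathbb F$ of Appendix~\ref{a:lin}.
The space $\mathbb G$ embeds into $C([0,T];H^{5/4})$, so its elements are bounded. It is
a Banach algebra, because $\|\nabla f\|_{L^4}^2\le C\|f\|_{L^\infty}\|f\|_2$.

For small $W\in\mathbb E$ we have
\[
\nabla\Phi\in W^{1,3}(H^1)\cap L^3(H^2)\subset\mathbb G\cap C(H^{3/2}),\qquad
\pa_t\Phi\in L^3(H^2).
\]
Hence $u\circ\Phi\in\mathbb G$. The trace of $\nabla\Phi$ on $S^1$ belongs to
$C^{2/3}(H^{1/2})\cap C(H^1)\subset C^{1/3}(H^{3/4})$. The last space is an algebra of
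pointwise multipliers of $\mathbb B$.

In \eqref{weak}, let $\vp$ be the Piola image of a fixed $\hat\vp\in\bV(\Omega_0)$, and
integrate the viscous term by parts. The left-hand side becomes
\[
\int_{\Omega_0}f\cdot\hat\vp+\int_{S^1}b\cdot\hat\vp+\int_{S^1}h\,\hat\vp\cdot\be .
\]
Up to bounded coefficients, $f$ consists of $u\circ\Phi$ and its derivatives
$\pa_t,\nabla,\nabla^2$, and of the products of $\nabla(u\circ\Phi)$ with $\pa_t\Phi$
and with $\nabla^2\Phi$. These products lie in $C(L^2)\cdot L^3(L^\infty)$ and in
$L^3(L^4)\cdot C(L^4)$. So $f\in L^3(L^2)$. The viscous traction $b$ is linear in the
trace of $\nabla(u\circ\Phi)$, with coefficients that are smooth functions of
$\nabla\Phi$. So $b\in\mathbb B^2$. The function $h$ is the bracket in the last integral
of \eqref{weak}, and $h\in L^3(H^{1/2})$. Thus the functional belongs to $\mathbb F$.

The two equations \eqref{kin} take values in $C([0,T];\R^2)$ and $L^3(H^{3/2}_\perp)$.
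All these expressions are built from bounded multilinear maps, smooth functions of $a$,
and analytic functions in Banach algebras. They are therefore smooth in $(a,W,\om,g)$.

\emph{Step 2. Solvability.}
At a constant solution $(a_0,0)$ with $\om=g=0$, the linearization consists of problem
\eqref{lin} in $\Omega_{\varpi(a_0)}$, followed by a quadrature for $a$. It is invertible
by Proposition~\ref{p:lin}, so the implicit function theorem applies. The bounds are
uniform because the system does not depend on $a$ outside a compact set. Any solution
with small $W_0$ is small on a short time interval. There the linear estimate, applied
to a difference of solutions, gives uniqueness, and this argument can be repeated.

\emph{Step 3. Contraction.}
The linearized time-one map on $\Y$ depends continuously on $a_0$ in operator norm. Its
spectral radius is less than $1$ by Proposition~\ref{p:lin}. By compactness, its powers
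tend to zero uniformly in $a_0$.
\end{proof}

\subsection{Existence of the slow manifold}

We use the following form of the theorem on attractive invariant manifolds of maps and
their stable foliations; see \cite[Chapters 1, 3 and 4]{NS13}.

\begin{theorem}[\cite{NS13}]\label{t:NS}
For $k\in\mathbb N$ and $\mathsf L>0$ there exist $\delta,C>0$ with the following
property. Let $B_r$ be a ball centered at $0$ in a Banach space, and let
$\mathcal P=(\mathcal P_1,\mathcal P_2):\R^m\times B_r\to\R^m\times B_{r/2}$. Assume that
$\mathcal P_1(\xi,W)-\xi$ and $\mathcal P_2$ are bounded together with their derivatives
up to order $k+1$, and that
\[
\|\pa_\xi\mathcal P_1-\mathrm{Id}\|\le\delta,\quad\|\pa_\xi\mathcal P_2\|\le\delta,\quad
\|\pa_W\mathcal P_1\|\le\mathsf L,\quad\|\pa_W\mathcal P_2\|\le\tfrac14 .
\]
Then the points that have an infinite backward orbit form the graph $\mathcal M$ of a
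$C^k$-map $\sigma:\R^m\to B_r$, and $\mathcal P\mathcal M=\mathcal M$. For every
$U=(\xi,W)$ there is $U^*\in\mathcal M$ with
\[
\|\mathcal P^jU-\mathcal P^jU^*\|\le C2^{-j}\|W-\sigma(\xi)\|,\qquad j\ge0 .
\]
If two points have the same $W$-component and their orbits differ by $O(2^{-j})$, then
they coincide.
\end{theorem}

From now on $g=3\ga\om/\ep^2$.

\begin{proposition}\label{p:slow}
There are $C,T>0$ such that, for every small $\delta_0>0$, there is a $C^{12}$-map
$\sigma(a;\om,\ga)\in\Y$, defined for $a\in\R^2$, $|\ga|\le\ga_+$ and small $|\om|$, with
the following properties for the modified system:
\begin{itemize}
\item[(i)] $\|\sigma\|_\Y<\delta_0$, $\sigma=0$ for $\om=0$, and the graph
$\{W=\sigma(a;\om,\ga)\}$ is invariant.
\item[(ii)] Every solution $U$ with $\|W(0)\|_\Y<\delta_0$ is global, and there is a
solution $U^*$ on the graph with
$\|U(t)-U^*(t)\|\le C2^{-t/T}\|W(0)-\sigma(a(0);\om,\ga)\|$.
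\item[(iii)] Two such solutions with the same $W(0)$ and with difference $O(2^{-t/T})$
coincide.
\end{itemize}
\end{proposition}

\begin{proof}
Take $T$ large as in Proposition~\ref{p:flow}. Write $\om=\om_1\sin\varsigma_1$ and
$\ga=2\ga_+\sin\varsigma_2$, and treat $\varsigma_1,\varsigma_2$ as unknowns that are
constant in time. Let $\xi=(a,\varsigma_1,\varsigma_2)$, and let $\mathcal P$ be the
time-$T$ map on $\R^4\times B_{\delta_0}$.

For $\om_1=0$ we have $\mathcal P(\xi,0)=(\xi,0)$. Hence
$\pa_\xi\mathcal P_1-\mathrm{Id}$ and $\pa_\xi\mathcal P_2$ are $O(\delta_0+\om_1)$, and
$\mathcal P_2(\xi,0)=O(\om_1)$. So Theorem~\ref{t:NS} applies if
$\om_1\ll\delta_0\ll1$, and it gives a graph $\mathcal M$ with $\sigma=O(\om_1)$.

For $t\in[0,T]$, the time-$t$ map commutes with $\mathcal P$ and sends $\mathcal M$ into
$\R^4\times B_{\delta_0}$. The image consists of points with infinite backward orbits,
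so it lies in $\mathcal M$. The equilibria for $\om=0$ lie in $\mathcal M$ for the same
reason. The remaining statements follow from Theorem~\ref{t:NS} and the Lipschitz
continuity of the time-$t$ maps.
\end{proof}

\subsection{The reduced vector field}

Let $\mathbf W_a$ be the space of those $\vp\in\bV(\Omega_a)$ whose normal component on
the inner circle is that of a translation:
$\vp\cdot\be=Z[\vp]\cdot\be$ for some $Z[\vp]\in\R^2$. Define $u_1\in\mathbf W_a$ and a
vector field $X^\ep$ by
\begin{equation}\label{u1}
\fa(u_1,\vp)=3\pi\ga\ep^{-2}\,\bk\cdot Z[\vp]\quad(\vp\in\mathbf W_a),
\qquad X^\ep=a^\perp-\ep^{-1}Z[u_1].
\end{equation}
Let $\dot u_1=X^\ep\cdot\nabla_au_1$, the derivative being taken at fixed $\bx$. Define
$u_{\rm in}\in\mathbf W_a$ and $Y^\ep$ by
\begin{equation}\label{uin}
\begin{gathered}
\fa(u_{\rm in},\vp)=-\int_{\Omega_a}
\bigl(\dot u_1+(\bx^\perp+u_1)\cdot\nabla u_1+u_1^\perp\bigr)\cdot\vp-\pi z\cdot Z[\vp]
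\quad(\vp\in\mathbf W_a),\\
Y^\ep=-\ep^{-3}Z[u_{\rm in}].
\end{gathered}
\end{equation}
Both problems are uniquely solvable by Korn's inequality, and the solutions are smooth
in $(a,\ga)$. Let $\mathsf R=\operatorname{diag}(1,-1)$. The field
$-\mathsf Ru_1(\mathsf R\bx)$ solves \eqref{u1} for the eccentricity $\mathsf Ra$. Hence
$X^\ep$ is reversible:
\begin{equation}\label{rev}
X^\ep(\mathsf Ra)=-\mathsf RX^\ep(a).
\end{equation}

\begin{proposition}\label{p:red}
In the time $\tau=\om t$, the motion on the slow manifold is given for $|a|\le r_1$ by
\begin{equation}\label{red}
\frac{\mathrm da}{\mathrm d\tau}
=X^\ep+\om\bigl(\La\ep^2Y^\ep+Y^\ep_{\rm cap}\bigr)+\om^2\mathcal R .
\end{equation}
The field $Y^\ep_{\rm cap}(a;\ga)$ is of class $C^9$ and does not depend on $\La$ or
$\om$. The remainder $\mathcal R$ is bounded in $C^9$ with respect to $(a,\ga)$ as
$\om\to0$.
\end{proposition}

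\begin{proof}
Write $\sigma=\om\sigma_1+\om^2\sigma_2+O(\om^3)$. On the manifold, $a_t=O(\om)$ and
$W_t=\pa_a\sigma\,a_t=O(\om^2)$ in $\Y$. For fixed $\hat\vp$, the left-hand side of
\eqref{weak} is a smooth function of $(a,W,a_t,W_t,\om,\ga)$ with $W,W_t\in\Y$. We may
therefore compare powers of $\om$ in \eqref{weak} and \eqref{kin}. After transport to
$\Omega_a$, each $\sigma_j$ solves a problem
\begin{equation}\label{order}
\fa(u,\vp)-\int_{S^1}(\eta_{\theta\theta}+\eta)\,\vp\cdot\be=\ell_j(\vp)
\quad(\vp\in\bV),\qquad \Pi(u\cdot\be)=k_j .
\end{equation}
This problem has at most one solution. Indeed, if $k_j=0$, then $u\in\mathbf W_a$, and
$u$ is determined by the test functions in $\mathbf W_a$, for which the boundary
integral vanishes. The other test functions then determine $\eta$.

At first order, $k_1=0$ and $\ell_1$ is the gravity term. So the velocity in $\sigma_1$
is $u_1$, and $\sigma_1$ does not depend on $\La$.

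At second order, $k_2$ and $\ell_2$ are determined by $\sigma_1$. They depend on $\La$
only through the terms of \eqref{weak} that carry the factor $\La$. On $\mathbf W_a$,
these terms contribute $\La$ times the right-hand side of \eqref{uin} to $\ell_2$. Hence
the velocities in $\sigma_2$ for two values $\La,\La'$ differ by
$(\La-\La')u_{\rm in}$. Inserting this in the first equation of \eqref{kin} gives
\eqref{red}.
\end{proof}

\section{The thin-film limit of the reduced vector field}\label{s:thin}

Only the two linear elliptic problems \eqref{u1} and \eqref{uin} have to be studied for
$\ep\to0$. Define $Q,Q_{\rm in}\in\T$ and vector fields $X,Y$ by
\begin{align}
\av{Q\phi/H^3}&=-\ga\av{\phi\cos\theta}\quad(\phi\in\T),
& X\cdot\be&=-H_\theta-Q_\theta,\label{Q}\\
\av{Q_{\rm in}\phi/H^3}&=-\tfrac2{35}\av{K\phi}\quad(\phi\in\T),
& Y\cdot\be&=-\pa_\theta Q_{\rm in}.\label{Qin}
\end{align}
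Here a dot denotes $X\cdot\nabla_a$, and
\begin{equation}\label{K}
K=7\,\frac{\dot Q+Q_\theta}{H}+17\,\frac{QQ_\theta}{H^2}-9\,\frac{Q^2H_\theta}{H^3}.
\end{equation}
This is the inertial term of the film model of Ruyer-Quil and Manneville \cite{RM00},
written for a moving wall.

\begin{proposition}\label{p:thin}
As $\ep\to0$, we have $X^\ep\to X$ and $Y^\ep\to Y$ with all derivatives, uniformly for
$|a|\le r_1$ and $|\ga|\le\ga_+$.
\end{proposition}

\begin{proof}
\emph{Step 1. Stream functions.}
Write $\bx=z+r\be$ with $r=1+\ep H_\ep(1-s)$. The wall is $s=0$ and the free surface is
$s=1$. Fields in $\mathbf W_a$ have the form
\[
u=\frac{\Psi_s}{H_\ep}\,\be^\perp
+\frac\ep r\Bigl(\Psi_\theta+(1-s)\frac{\pa_\theta H_\ep}{H_\ep}\Psi_s\Bigr)\be,
\qquad Z[u]\cdot\be=\ep\Psi_\theta(\theta,1),
\]
where $\Psi$ ranges over the fixed space
\[
\mathcal S=\{\Psi\in H^2(S^1\times(0,1)):\ \Psi=\Psi_s=0\text{ at }s=0,\
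\Psi(\cdot,1)\in\T\}.
\]
The form $\ep\fa$ becomes a form $\fa_\ep$ on $\mathcal S$. Its coefficients are smooth
in $(\theta,s,a,\ep)$ up to $\ep=0$, and
\[
\fa_0(\Psi,\Xi)=\iint H^{-3}\Psi_{ss}\Xi_{ss}\dd s\dd\theta .
\]
Cut $\Omega_a$ into sectors of angle comparable to $\ep$. After dilation by $1/\ep$,
they are $C^1$-small perturbations of rectangles from a compact family, and $u$ vanishes
on one side. So Korn's inequality holds uniformly in $\ep$. It follows that, for some
fixed $m$,
\begin{equation}\label{coer}
\fa_\ep(\Psi,\Psi)\ge C^{-1}\ep^m\|\Psi\|_2^2 .
\end{equation}

\emph{Step 2. Expansions to all orders.}
Consider the problem $\fa_\ep(\Psi,\Xi)=\ell_\ep(\Xi)$ for $\Xi\in\mathcal S$, where
$\ell_\ep(\Xi)=\sum_{|\alpha|\le2}\iint f_\alpha\pa^\alpha\Xi$ and the $f_\alpha$ are
smooth in $(\theta,s,a,\ga,\ep)$ up to $\ep=0$. Insert a formal power series in $\ep$.
Integrate by parts in $\theta$, and express $\Xi$ and $\Xi_s$ as integrals of
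$\Xi_{ss}$. Each coefficient of the series then has to solve
$\fa_0(\Psi,\Xi)=\iint f\,\Xi_{ss}$ with a smooth $f$.

This problem has a smooth solution. Indeed, $\int_0^1(1-s)\Xi_{ss}\dd s=\Xi(\theta,1)$.
Put $\bar f=\int_0^1(1-s)f\dd s$, and let $\tilde Q$ be the unique element of $\T$ with
$q:=\tilde Q/H^3-\bar f\perp\T$. Then $\Psi_{ss}=H^3\bigl(f+3(1-s)q\bigr)$ defines the
solution, and $\Psi(\cdot,1)=\tilde Q$.

The truncated series leaves a residual of arbitrarily high order in $\ep$. By
\eqref{coer}, the solution operator and each of its $a$-derivatives grow at most like a
power of $1/\ep$. Hence the series is an asymptotic expansion of the true solution in
$H^2$, together with all derivatives in $(a,\ga)$. The same is true if $\ell_\ep$ is only
approximated to arbitrary order by functionals of the above form.

\emph{Step 3. Problem \eqref{u1}.}
Here $\ell_\ep(\Xi)=-3\ga\int\cos\theta\;\Xi(\theta,1)\dd\theta$. The leading term of the
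solution is $\Psi=QP(s)$, with $P=\frac12(3s^2-s^3)$ and $Q$ from \eqref{Q}. Since
$a^\perp\cdot\be=-H_\theta$, we get $X^\ep\to X$. Note that
$\dot H+H_\theta=-Q_\theta$.

\emph{Step 4. Problem \eqref{uin}.}
Let $\ep^2\Psi_{\rm in}$ be the stream function of $u_{\rm in}$. It solves the problem of
Step 2 with
\[
\ell_\ep(\Xi)=-\iint\bigl(\dot u_1+(\bx^\perp+u_1)\cdot\nabla u_1+u_1^\perp\bigr)
\cdot\vp\;H_\ep r\dd s\dd\theta-\frac\pi\ep\,z\cdot Z[\vp].
\]
The last term is $O(\ep)$. Relative to the moving center $z$, the transporting velocity
is $r\be^\perp+u_1-Z[u_1]$, and its radial component is $O(\ep)$. So in the coordinates
$(\theta,s)$ the material derivative has no negative powers of $\ep$. By Step 3, Step 2
applies.

With $\bar u=Q/H$, the limit of the material derivative is
\[
X\cdot\nabla_a+(1+\bar uP')\,\pa_\theta+\frac{Q_\theta}H\,(s-P)\,\pa_s .
\]
The radial components of $u_1$ and $\vp$ are $O(\ep)$. Hence the term $u_1^\perp$ and the
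derivatives of $\be,\be^\perp$ do not contribute to the limit. Take $\Xi=\phi P$ with
$\phi\in\T$. Since
\[
\int_0^1P'^2=\tfrac65,\qquad\int_0^1P'^3=\tfrac{54}{35},\qquad
\int_0^1(s-P)P''P'=\tfrac6{35},
\]
we obtain
\[
\ell_0(\phi P)=-\int\Bigl(\tfrac65(\dot{\bar u}+\bar u_\theta)
+\tfrac{54}{35}\bar u\bar u_\theta+\tfrac6{35}\frac{\bar uQ_\theta}H\Bigr)\phi\dd\theta
=-\tfrac6{35}\int K\phi\dd\theta .
\]
On the other hand, $\fa_0(\Psi,\phi P)=3\int H^{-3}\Psi(\theta,1)\phi\dd\theta$. Therefore
$\Psi_{\rm in}(\cdot,1)\to Q_{\rm in}$, and $Y^\ep\to Y$.
\end{proof}

\section{The Hopf bifurcation and the branch of cycles}\label{s:Hopf}

\subsection{The integrable limit and its Melnikov function}

Let $a=r(\cos\alpha,\sin\alpha)$, $\mathsf C=\cos(\theta-\alpha)$ and
$\mathsf S=\sin(\theta-\alpha)$. The means of $H^{-3}$ times $1$, $\mathsf C$,
$\mathsf C^2$, $\mathsf S^2$ are $(2N^5)^{-1}$ times $2+r^2$, $-3r$, $1+2r^2$, $N^2$.
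Consequently, the solution $\tilde Q\in\T$ of $\av{\tilde Q\phi/H^3}=\av{f\phi}$,
$\phi\in\T$, is
\begin{equation}\label{inv}
\tilde Q=2N^3\bigl(\av{f\be}\cdot\be-\av f\bigr)+3N\av{fH}H .
\end{equation}
With $A=\ga N^3$ and $B=\frac32\ga Nx$, this gives
\begin{equation}\label{X}
Q=-A\cos\theta-BH,\qquad
X=\bigl(-(1-B)y,\ (1-B)x-A\bigr)=\tfrac25N^{9/2}(\nabla I)^\perp .
\end{equation}
In particular, $\dot N=\ga N^2y$.

The zeros of $X$ therefore have $y=0$ and satisfy \eqref{x0}. The function
$x/\bigl(\sqrt{1-x^2}(1+x^2/2)\bigr)$ has positive derivative and maps $(0,1)$ onto
$(0,\infty)$. So there is exactly one zero $(x_0,0)$, and $N_0=\sqrt{1-x_0^2}$ has negative
derivative in $\ga$. Moreover, $N_0=N_*$ exactly for $\ga=\ga_*$. At this zero, $\nabla X$
has trace $0$ and determinant
\begin{equation}\label{det}
\frac{2(3-3N_0^2+2N_0^4)}{(3-N_0^2)^2}>0 .
\end{equation}
Since $I\to\infty$ as $|a|\to1$, the function $I$ has a nondegenerate minimum $I_0(\ga)$
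at $(x_0,0)$. Every other level set is a periodic orbit of $X$.

We also write $I$ for the value of a level. In the rest of this section, $s=N^2$ and
$c=4/(25\ga^2)$. On the level curve, $y^2$ equals
\begin{equation}\label{F}
F=1-s-c\,(1-Is^{5/4})^2/s .
\end{equation}
This function is strictly concave in $s$, because
$F_{ss}=-cs^{-3}\bigl(2+\frac38Is^{5/4}+\frac34I^2s^{5/2}\bigr)<0$. For $I>I_0$ it is
positive exactly on an interval $(s_-,s_+)$. Put $n=1/(1+N)$ and
\[
D=n^2(117+192N+77N^2+12N^3),\qquad E=n^2(37N^3+17N^2-13N-3).
\]

\begin{lemma}\label{l:Mel}
On the periodic orbit of level $I$ we have
$\oint\nabla I\cdot Y\dd\tau=\frac{3\ga}{70}M(I,\ga)$, where
\begin{equation}\label{Mel}
M(I,\ga)=\int_{s_-}^{s_+}\sqrt F\,\psi\dd s,\qquad\psi=N^{-5/2}E-ID .
\end{equation}
\end{lemma}

The computation is given in Appendix~\ref{a:Mel}.

\subsection{Zeros of the Melnikov function}

In this subsection a prime denotes $\pa_N$, and integrals are taken over $(s_-,s_+)$
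with respect to $s$.

\begin{lemma}\label{l:elem}
On $(0,1]$ we have $99.5\le D\le117$ and $-\frac72\le E\le10N^{5/2}$. If
$-\frac87\le I\le\frac19$, then on $[\frac14,1]$ the function $N^3\psi'$ is strictly
decreasing and less than $18$.
\end{lemma}

\begin{proof}
We have $D=12/n+41+74n-10n^2$ and $E=37/n-94+64n-10n^2$. Thus $D$ decreases from $117$
to $99.5$, and $E$ is convex. The bound $E\ge-\frac72$ is equivalent to
$74N^3+41N^2-12N+1\ge0$, which holds because the quadratic part is positive. Next,
\[
(N^3D')'=N^2(36-74n^2-148n^3+60n^4)\in[-37,3].
\]
Indeed, $N^2n^2\le\frac14$, $N^2n^3\le\frac18$, and the bracket is largest at
$n=\frac12$.

Let $\chi=NE'-\frac52E=198-\frac{111}{2n}-224n+109n^2-20n^3$. Then
$N^3\psi'=N^{-1/2}\chi-IN^3D'$. We have $\chi(\frac14)=8.945$ and
$\chi'(\frac14)=0.82$. On $[\frac14,1]$,
\[
\chi''=-n^5\bigl(448n^{-2}-654n^{-1}+240\bigr)<-3 .
\]
So $\frac12\chi-N\chi'$ increases on $[\frac14,1]$ and exceeds $4.2$. Hence
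$(N^{-1/2}\chi)'<-4.2$. Since $\frac{37}9<4.2$ and $\frac{24}7<4.2$, the function
$N^3\psi'$ is strictly decreasing. Its value at $\frac14$ is $17.89+0.3925\,I<18$.

Taking $I=0$, we see that $N^{-5/2}E$ is a concave function of $N^{-2}$ for
$N\ge\frac14$. The tangent at $N=1$ gives
$N^{-5/2}E\le9.5+\frac18(N^{-2}-1)<10$ for $N\ge\frac12$. For $N\le\frac12$ we have $E<0$
by convexity.
\end{proof}

The next proposition yields both the uniqueness of the cycle and the direction of the
bifurcation.

\begin{proposition}\label{p:zeros}
Let $\ga>0$, $I>I_0(\ga)$ and $M(I,\ga)=0$. Then $\pa_IM\le-9\int\sqrt F$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:elem}, $\psi<0$ for $I\ge\frac19$. Hence $I<\frac19$ and
$F_I=2cN^{1/2}(1-IN^{5/2})>0$. Since $\pa_I\psi=-D\le-99.5$, it suffices to prove that
\begin{equation}\label{goal}
\int\frac{F_I}{2\sqrt F}\,\psi\le90\int\sqrt F .
\end{equation}

\emph{Step 1. The case $s_-\ge\frac1{16}$: a comparison function.}
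Here $N\ge\frac14$. Since $\psi$ changes sign, $I>-112/99.5>-\frac87$. Let
\[
\Theta=-4F-3NF'=-4+10N^2+c\bigl(-2N^{-2}-11IN^{1/2}+13I^2N^3\bigr).
\]
Then $\sqrt F\,\Theta=-4\pa_s(sF^{3/2})$. So $\int\sqrt F\,\Theta=0$ on every level, and
differentiation in $I$ gives
\begin{equation}\label{Theta}
\int\frac{F_I}{2\sqrt F}\,\Theta=c\int\sqrt F\,\bigl(11N^{1/2}-26IN^3\bigr).
\end{equation}
The inequality $F\ge0$ implies $c<\frac13$. It follows that
\[
N^3\Theta'=20N^4+c\bigl(4-\tfrac{11}2IN^{5/2}+39I^2N^5\bigr)
\]
is positive and increasing on $[\frac14,1]$.

For $\beta\ge0$, the function $\psi-\beta\Theta$ is therefore strictly concave in the
variable $N^{-2}$. Its integral against $\sqrt F$ vanishes. So the set where it is
nonnegative is a nondegenerate proper subinterval $[p_\beta,q_\beta]$ of $[s_-,s_+]$,
which depends continuously on $\beta$.

For large $\beta$ we have $p_\beta=s_-$, since $\Theta$ is increasing and has mean zero.
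For $\beta=0$ we have $q_0=s_+$. This follows from concavity once we know that
$\psi|_{N=1}=9.5-99.5I\ge0$. If this inequality failed, then
$\psi'|_{N=1}=4I-\frac14>0$, and $\psi$ would be negative on all of $[\frac14,1]$.

The function $2F/F_I$ vanishes at $s_\pm$ and is positive between them. By continuity,
there is $\beta>0$ for which it takes the same value $\lambda$ at $p_\beta$ and $q_\beta$.
Since the subinterval is proper, $\lambda>0$ and both points are interior.

\emph{Step 2. The case $s_-\ge\frac1{16}$: the estimate.}
The function $s(2F-\lambda F_I)$ is a combination of $1,N^2,N^{5/2},N^4,N^5$. The
coefficients of $1,N^2,N^4$ have the signs $-,+,-$. By Descartes' rule, it has at most
three positive zeros, counted with multiplicity. It is negative at $s_\pm$, so
$p_\beta,q_\beta$ are its only zeros in $(s_-,s_+)$, and they are simple. Thus
\[
\Bigl(\frac{F_I}{2F}-\frac1\lambda\Bigr)(\psi-\beta\Theta)\le0\qquad\text{on }(s_-,s_+).
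\]
Integrating against $\sqrt F$ and using \eqref{Theta}, we find
\[
\int\frac{F_I}{2\sqrt F}\,\psi\le\beta c\int\sqrt F\,\bigl(11N^{1/2}-26IN^3\bigr).
\]
By Rolle's theorem, $\beta=\psi'/\Theta'$ at some point of the interval.

If $I\ge0$, then $N^3\Theta'\ge3c$. So $\beta c\le6$, and \eqref{goal} follows.

If $I<0$, then $F\ge0$ gives $cN^{-2}\le1-N^2$. Hence $N^3\Theta'\ge\frac{21}4c$ and
$\beta c\le\frac{24}7$. Also $\Theta\ge12N^2-6$, so that
$\int\sqrt FN^3\le\frac12\int\sqrt F$. Since $\frac{24}7(11+13\cdot\frac87)<90$, we
obtain \eqref{goal} again.

\emph{Step 3. The case $s_-<\frac1{16}$.}
The equation $F(s_-)=0$ and $I<\frac19$ give $c<\frac1{16}$. Let $\bar F=\max F$ and
$l=s_+-s_-$. By concavity of $F$,
\begin{equation}\label{conc}
\int\sqrt F\ge\tfrac23\,l\bar F^{1/2},\qquad
\int F^{-1/2}\le2l\bar F^{-1/2}\le\frac3{\bar F}\int\sqrt F .
\end{equation}
Put $J=\max(-I,0)$. We claim that $\sqrt c\,J\le\frac15$. Suppose not. From $M=0$,
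Lemma~\ref{l:elem} and $s_-\ge c$, we get
\[
66\,Jl\le14\bigl(s_-^{-1/4}-s_+^{-1/4}\bigr)\le14\,c^{-1/4}\,l/s_+ .
\]
So $Js_+\le\frac29c^{-1/4}$, and therefore $s_+\le\frac59$. With $b=(s_+/c)^{1/4}$, the
equation $F(s_+)=0$ gives
\[
\tfrac23b^2\le b^2\sqrt{1-s_+}=1+Js_+^{5/4}\le1+\tfrac29b .
\]
Hence $b<\sqrt2$, $s_+<\frac14$ and $j:=Js_+^{5/4}<\frac13$. But then
\[
s_+F_s(s_+)=-s_++(1-s_+)\Bigl(1-\frac52\,\frac j{1+j}\Bigr)>-\frac14+\frac34\cdot\frac38>0,
\]
which is impossible at the right endpoint. The claim is proved.

It follows that
$\bar F\ge F|_{s=1/4}\ge\frac34-4\bigl(\frac14+\frac152^{-5/2}\bigr)^2>0.42$ and
$F_I\psi\le2c(1+J)(10+117J)<24$. Now \eqref{conc} gives \eqref{goal}, because
$36/0.42<90$.
\end{proof}

\begin{proposition}\label{p:mu}
The function $\mu=M/\int\sqrt F$ extends smoothly to $I=I_0(\ga)$, and:
\begin{itemize}
\item[(i)] $\mu(I_0(\ga),\ga)$ has the sign of $\ga-\ga_*$, and its derivative at $\ga_*$
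is positive;
\item[(ii)] $\pa_I\mu\le-9$ at all zeros of $\mu$, including $(I_0(\ga_*),\ga_*)$;
\item[(iii)] for $\ga\le\ga_*$ we have $\mu<0$ on $(I_0,\infty)$; for $\ga>\ga_*$ the
function $\mu(\cdot,\ga)$ has exactly one zero $I_\ga$, and $I_0<I_\ga<\frac19$.
\end{itemize}
\end{proposition}

\begin{proof}
Both $M$ and $\int\sqrt F$ are integrals of smooth one-forms over the level curve. By the
Morse lemma and Stokes' theorem, they are smooth in $(I,\ga)$ up to $I=I_0$ and vanish
there. The denominator equals $\iint x\dd x\dd y$ over the enclosed region. Its zero is
simple because $x_0>0$. So $\mu$ is smooth, and its boundary value is the value of
$\psi$ at $(x_0,0)$. There $\ga x_0N_0=2(1-N_0^2)/(3-N_0^2)$, and substitution gives
\[
\mu(I_0(\ga),\ga)=\frac{5\,\mathsf p(N_0)}{N_0^{5/2}(1+N_0)(3-N_0^2)} .
\]
This proves (i). By (i), the point $(I_0(\ga_*),\ga_*)$ is a limit of zeros with
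$I>I_0$. So (ii) follows from Proposition~\ref{p:zeros}. Statement (iii) follows from
(i), (ii) and the fact that $\mu<0$ for $I\ge\frac19$.
\end{proof}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:limit}}\label{ss:proof}

\emph{Step 1. Choice of the parameters.}
Choose $I_1$ and $r_1<1$ such that, for all $\ga\in[\ga_-,\ga_+]$,
\[
\{|a|\le r_0\}\subset\{I<I_1-1\},\qquad\{I\le I_1+1\}\subset\{|a|<r_1\}.
\]
Write the right-hand side of \eqref{red} as $X^\ep+\delta\tilde Y$, where
\[
\delta=\om\La\ep^2,\qquad
\tilde Y=Y^\ep+\frac{Y^\ep_{\rm cap}+\om\mathcal R}{\La\ep^2}.
\]
Choose first $\ep$ small, then $\La$ large, and then $\om$ small. By
Propositions~\ref{p:red} and~\ref{p:thin}, this makes $\delta$ and the $C^8$-norms of
$X^\ep-X$ and $\tilde Y-Y$ with respect to $(a,\ga)$ as small as we wish.

\emph{Step 2. The return map.}
For $0\le\delta'\le\delta$, the field $X^\ep+\delta'\tilde Y$ has exactly one zero $a_*$
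in $\{|a|\le r_1\}$. It is close to $(x_0,0)$ and has nonreal eigenvalues. Consider the
orbit through $a_*+(\xi,0)$, where $\xi$ ranges from a small negative number up to the
value $\xi_1>0$ with $I(x_0+\xi_1,0)=I_1$. After one turn it returns to
$a_*+(\xi+\Delta,0)$. Polar coordinates at $a_*$ show that $\Delta(\xi,\ga,\delta')$ is of
class $C^6$, also at $\xi=0$, and that it depends continuously in $C^6$ on
$(X^\ep,\tilde Y)$.

Clearly $\Delta=0$ for $\xi=0$. We also have $\Delta=0$ for $\delta'=0$. Indeed, by
\eqref{rev} the zero of $X^\ep$ lies on the axis $y=0$, and every orbit of $X^\ep$ that
meets this axis twice is closed. Hence, for $\delta'=\delta$,
\[
\Delta=\delta\,\xi\,m(\xi,\ga),
\]
where $m$ is $C^2$-close to the function $m_0$ that corresponds to $(X,Y)$ and
$\delta=0$. For the field $X+\delta Y$, the increment of $I$ in one turn is
$\delta\oint\nabla I\cdot Y\dd\tau+O(\delta^2)$. So Lemma~\ref{l:Mel} gives
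\[
m_0=\frac{3\ga\int\sqrt F}{70\,\xi\,\pa_xI}\;\mu\qquad\text{at the point }(x_0+\xi,0).
\]
The first factor is smooth and positive, also at $\xi=0$.

\emph{Step 3. The planar phase portrait.}
By Proposition~\ref{p:mu}, at $(0,\ga_*)$ we have
\[
m_0=\pa_\xi m_0=0,\qquad\pa_\ga m_0>0,\qquad\pa_\xi^2m_0<0 .
\]
Fix a small rectangle $|\xi|\le\xi_0$, $|\ga-\ga_*|\le\beta_0$ on which the two
inequalities hold. Take $\beta_0$ so small that, for these $\ga$, we have $m_0<0$ whenever
$|\xi|\ge\xi_0/2$. The function $m$ has the same strict properties. Define $\ga_c$ by
$m(0,\ga_c)=0$.

In the rectangle, $m$ is strictly concave in $\xi$. Its nonzero roots come in pairs of
opposite signs, because a cycle surrounds $a_*$. If $\ga\le\ga_c$, then $m(0,\ga)\le0$,
and concavity excludes such a pair. So $m<0$ for $\xi\ne0$, and in particular
$\pa_\xi m(0,\ga_c)=0$. If $\ga>\ga_c$, there is exactly one positive root. It satisfies
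$\pa_\xi m<0$, and by Taylor's formula it is comparable to $\sqrt{\ga-\ga_c}$.

For $\ga\le\ga_*-\beta_0$, the function $m_0$ is negative on $[0,\xi_1]$. For
$\ga\ge\ga_*+\beta_0$, it has exactly one root there. This root is interior and satisfies
$\pa_\xi m_0<0$. By compactness, $m$ inherits both properties.

Consequently, every orbit starting in $\{I<I_1-\frac12\}$ remains in
$\{I<I_1+\frac12\}$. For $\ga\le\ga_c$ it converges to the stable equilibrium $a_*$. For
$\ga>\ga_c$ the equilibrium is a repeller, and all other orbits converge to a single
hyperbolic attracting cycle. The eigenvalues $\lambda_\pm$ at $a_*$ satisfy
\[
\exp\bigl(2\pi\operatorname{Re}\lambda_\pm/|\operatorname{Im}\lambda_\pm|\bigr)
=1+\delta\,m(0,\ga).
\]
So $\operatorname{Re}\lambda_\pm$ has the sign of $\ga-\ga_c$ and has positive derivative
at $\ga_c$.

\emph{Step 4. Return to the Navier--Stokes system.}
Let $U_\ga$ and $\mathcal O_\ga$ be the lifts of the equilibrium and of the cycle to the
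graph of $\sigma$. They lie in $\mathcal U$, since their eccentricities lie in
$\{I\le1\}$.

Let $U$ be a solution of the modified system that starts in $\mathcal U$, and let $U^*$ be
given by Proposition~\ref{p:slow}(ii). Then $\|U-U^*\|\le2C\delta_0$ for all times. We
choose $\delta_0$, before $\om$, so small that the eccentricity of $U^*(0)$ lies in
$\{I<I_1-\frac12\}$ and that of $U(t)$ stays in $\{|a|<r_1\}$. Then $U$ solves \eqref{NS}
for all $t\ge0$.

The estimate in Proposition~\ref{p:slow}(ii) transfers the convergence and stability
statements of Step 3 from $U^*$ to $U$. It also excludes other steady states and periodic
orbits in $\mathcal U$. If $\ga>\ga_c$ and $U(t)\to U_\ga$, then $U^*\equiv U_\ga$, because
$a_*$ is a repeller. Hence $U(t)-U_\ga=O(2^{-t/T})$, and
Proposition~\ref{p:slow}(iii) shows that $W(0)$ determines $a(0)$. This proves
Theorem~\ref{t:main}.

In the limit of Theorem~\ref{t:limit}, the reduced field tends to $X$ and $m$ tends to
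$m_0$. The assertions follow from \eqref{det} and Proposition~\ref{p:mu}. \qed

\appendix

\section{Maximal regularity for the linearized problem}\label{a:lin}

Fix $\ep,\La>0$ and $|a|<1$. We work in $\Omega_a$ and identify its inner boundary with
$S^1$. Let
\[
\mathbb G=W^{1,3}(0,T;L^2)\cap L^3(0,T;H^2),\qquad
\mathbb B=H^{1/4,3}(0,T;L^2(S^1))\cap L^3(0,T;H^{1/2}(S^1)),
\]
where $H^{1/4,3}$ is the Bessel potential space. We use the following standard facts.
\begin{itemize}
\item[(a)] Consider a weak solution of the stationary Stokes system with force in $L^2$
and no slip on the wall. Suppose that on $S^1$ either the traction is given in
$H^{1/2}$, or the tangential traction is given in $H^{1/2}$ and the normal velocity in
$H^{3/2}$. Then the velocity is in $H^2$ and the pressure in $H^1$, with the
corresponding estimates \cite{ADN64,SS73}.
\item[(b)] Mikhlin's multiplier theorem holds for operator symbols between Hilbert
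spaces \cite[Theorem 6.1.6]{BL76}.
\item[(c)] The map $u\mapsto\nabla u|_{S^1}$ is bounded from $\mathbb G$ to $\mathbb B$
\cite{DHP07}.
\item[(d)] Since $\frac14<\frac13$, extension by zero in time is bounded on $\mathbb B$,
and so is multiplication by functions in $C^{1/3}([0,T];H^{3/4}(S^1))$ \cite{MV15}.
\end{itemize}

Let $\mathbb F$ be the space of functionals
$\vp\mapsto(f,\vp)+\int_{S^1}b\,\vp\cdot\be^\perp$ on $\bV$, with $f\in L^3(0,T;\mathbf H)$
and $b\in\mathbb B$. The pair $(f,b)$ is determined by the functional. The space
$\mathbb F$ contains $\int_{S^1}h\,\vp\cdot\be$ for $h\in L^3(H^{1/2})$, because this
integral equals $-(\nabla\tilde h,\vp)$ for any $H^1$-extension $\tilde h$ of $h$. With
$L\eta=-\eta_{\theta\theta}-\eta$, the linearized problem is
\begin{equation}\label{lin}
\begin{gathered}
\La(u_t,\vp)+\fa(u,\vp)+\int_{S^1}L\eta\;\vp\cdot\be
=(f,\vp)+\int_{S^1}b\,\vp\cdot\be^\perp\quad(\vp\in\bV),\\
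\eta_t-\Pi(u\cdot\be)=k .
\end{gathered}
\end{equation}

\begin{proposition}\label{p:lin}
Problem \eqref{lin}, together with the initial value, defines an isomorphism from
$\mathbb E$ onto $\mathbb F\times L^3(0,T;H^{3/2}_\perp)\times\Y$. For $f=b=k=0$, the
solution operator decays exponentially in the operator norm of $\Y$.
\end{proposition}

\begin{proof}
\emph{Step 1. The resolvent problem.}
Replace $\pa_t$ by $\lambda$ with $\operatorname{Re}\lambda\ge\lambda_0\ge1$, and
substitute $\eta=\lambda^{-1}(k+\Pi(u\cdot\be))$. The operator $L$ is positive on
$\T^\perp$. So the Lax--Milgram lemma gives a unique solution in
$\{u\in\bV:u\cdot\be\in H^1(S^1)\}$. The equation shows that $L\eta\in H^{-1/2}$. Hence
$u\cdot\be\in H^{3/2}$, and (a) gives $(u,\eta)\in\Y_1$. We claim that, for large
$\lambda_0$,
\begin{equation}\label{res}
|\lambda|\,\|(u,\eta)\|_{\Y_0}+\|(u,\eta)\|_{\Y_1}\le C\mathfrak d,\qquad
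\mathfrak d=\|f\|_0+\|k\|_{3/2}+\|b\|_{1/2}+|\lambda|^{1/4}\|b\|_0 .
\end{equation}

Define $S\eta\in\bV$ by $\fa(S\eta,\vp)=-\int L\eta\;\bar\vp\cdot\be$, with $\fa$ now
sesquilinear. Normal traces of fields in $\bV$ fill the mean-free part of $H^{1/2}$, so
$\|S\eta\|_1$ is equivalent to $\|\eta\|_{3/2}$. By (a), the field $\tilde u=u-S\eta$
satisfies $\|\tilde u\|_2\le C(\mathfrak d+|\lambda|\|u\|_0)$.

With $\zeta=\Pi(S\eta\cdot\be)$, the second equation reads
$\lambda\eta-\zeta=k+\Pi(\tilde u\cdot\be)$. Apply $\fa(S\,\cdot\,,S\eta)$ to it and use
\[
-\fa(S\zeta,S\eta)=\int L\zeta\;\bar\zeta\ge0 .
\]
This bounds $|\lambda|\|\eta\|_{3/2}$, and then also $\|\zeta\|_{3/2}$, by
$C(\mathfrak d+|\lambda|\|u\|_0)$. The field $S\eta$ has zero tangential traction, and its
normal velocity is now bounded in $H^{3/2}$. By (a), we control $\|S\eta\|_2$ and the
normal traction $L\eta$ in $H^{1/2}$. Thus
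\[
|\lambda|\|\eta\|_{3/2}+\|(u,\eta)\|_{\Y_1}\le C\bigl(\mathfrak d+|\lambda|\|u\|_0\bigr).
\]
On the other hand, testing the first equation with $u$ gives
\[
|\lambda|\|u\|_0^2+\|u\|_1^2\le C\bigl(\|f\|_0\|u\|_0
+\|b\|_0\|u\|_0^{1/2}\|u\|_1^{1/2}+\|\eta\|_{3/2}\|u\|_1\bigr).
\]
Hence $|\lambda|\|u\|_0\le C(\mathfrak d+|\lambda|^{1/2}\|\eta\|_{3/2})$. For large
$\lambda_0$ the last term can be absorbed, and \eqref{res} follows.

\emph{Step 2. The evolution problem.}
The map in the proposition is bounded by (c). To invert it, subtract an element of
$\mathbb E$ with the given initial value. Extend the remaining data by zero to $\R$, using
(d), and multiply them by $e^{-\lambda_0t}$.

By \eqref{res}, the map from $\bigl(f,k,(\lambda-\pa_\theta^2)^{1/4}b\bigr)\in\Y_0\times L^2$
to $\bigl(\lambda(u,\eta),(u,\eta)\bigr)\in\Y_0\times\Y_1$ is uniformly bounded. So is
$\lambda\pa_\lambda$ of this map, as one sees by differentiating the resolvent problem.
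Now (b) gives a solution in $\mathbb E$. It vanishes for $t<0$, because the symbol is
holomorphic in a right half-plane. Uniqueness follows from the energy identity for the
homogeneous problem,
\[
\frac12\frac{\mathrm d}{\mathrm dt}\Bigl(\La\|u\|_0^2+\int_{S^1}L\eta\;\bar\eta\Bigr)
+\fa(u,u)=0 .
\]

\emph{Step 3. Decay.}
By \eqref{res} with $b=0$, the homogeneous problem generates an analytic semigroup on
$\Y_0$. The domain of its generator lies in $\Y_1$, so the resolvent is compact. For an
eigenvalue with $\operatorname{Re}\lambda\ge0$, the energy identity gives $u=0$. Then
$L\eta=0$, and so $\eta=0$. Hence the semigroup decays exponentially on $\Y_0$. Since its
time-one map is bounded from $\Y_0$ to $\Y_1$, it also decays exponentially on $\Y$.
\end{proof}

\section{Proof of Lemma \ref{l:Mel}}\label{a:Mel}

Let $G=N^{-3/2}H$. By \eqref{Qin} and \eqref{inv}, we have
$Y=-\frac4{35}N^{9/2}\av{K\nabla_aG}^\perp$. Together with \eqref{X}, this gives
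$\oint\nabla I\cdot Y\dd\tau=\frac27\oint\vartheta$, where
\[
\vartheta=\av{K\,\mathrm d_aG}=N^{-3/2}\Bigl[r\av{K\mathsf S}\dd\alpha
+\Bigl(\av{K\mathsf C}+\frac{3r}{2N^2}\av{KH}\Bigr)\dd r\Bigr].
\]

\emph{Step 1. The moments of $K$.}
From \eqref{X},
\[
\dot A=3\ga^2N^4y,\qquad\dot B=-\tfrac32\ga Ny+\tfrac{15}4\ga^2N^2xy .
\]
Write $\mathsf c=\cos\theta$, insert $Q=-A\mathsf c-BH$ in \eqref{K}, and use
$\dot H+H_\theta=-Q_\theta$. After integrating by parts the terms with $H_\theta/H^2$ and
$H_\theta/H^3$, we get
\[
\av{K\phi}=\Bigl\langle\frac{7A\sin\theta-7\dot A\mathsf c+B^2H_\theta}H\,\phi
-7\dot B\phi
+AB\,\frac{9\mathsf c_\theta\phi-\mathsf c\phi_\theta}H
+A^2\,\frac{16\,\mathsf c\,\mathsf c_\theta\phi-9\mathsf c^2\phi_\theta}{2H^2}\Bigr\rangle .
\]
Here $H=1+r\mathsf C$ and $\mathsf c=\mathsf C\cos\alpha-\mathsf S\sin\alpha$. Means of
functions that are odd in $\mathsf S$ vanish. From $\av{1/H}=1/N$ and differentiation in
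$r$, we find
\[
\Bigl\langle\frac{\mathsf S^2}H\Bigr\rangle=n,\quad
\Bigl\langle\frac{\mathsf C^2}H\Bigr\rangle=\frac nN,\quad
\Bigl\langle\frac{\mathsf S^2\mathsf C}{H^2}\Bigr\rangle=-\frac{rn^2}N,\quad
\Bigl\langle\frac{\mathsf C^3}{H^2}\Bigr\rangle=-\frac{r(1+2N)n^2}{N^3}.
\]
Therefore
\begin{align*}
\av{K\mathsf S}&=7\ga N^3n\cos\alpha+\ga^2rN^2n^2\bigl[\tfrac72N^2(6+5N)\sin^2\alpha
-\tfrac14(9-3N+15N^2+13N^3)\cos^2\alpha\bigr],\\
\av{K\mathsf C}&=7\ga N^2n\sin\alpha
-\tfrac12\ga^2rN^3n^2(53+40N+N^2)\sin\alpha\cos\alpha,\\
\av{KH}&=\tfrac{21}2\ga Nr\sin\alpha
-\ga^2r^2N^2\bigl(\tfrac{105}4+\tfrac32N^2n-N^3n^2\bigr)\sin\alpha\cos\alpha .
\end{align*}

\emph{Step 2. Removal of an exact form.}
Subtract from $\vartheta$ the differential of
\[
7\ga N^{3/2}n\,y-\tfrac18\ga^2N^{1/2}n^2(9-3N+99N^2+83N^3)\,xy .
\]
Since $r\dd r=-N\dd N$, the result is
$\ga^2f_0\,(x\dd y-y\dd x)+(\ga f_1+\ga^2f_2x)\,y\dd N$, where
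\begin{gather*}
f_0=\tfrac38N^{1/2}n(19N^2+4N-3),\qquad f_1=-\tfrac{21}4N^{-3/2}(3+2N^2n),\\
f_2=\tfrac3{16}N^{-1/2}n^2(213+405N+391N^2+195N^3).
\end{gather*}

\emph{Step 3. Restriction to a level curve.}
Integration by parts replaces $f_0(x\dd y-y\dd x)$ by $-y(2f_0\dd x+xf_0'\dd N)$. On a
level curve of $I$,
\[
\ga xN=\tfrac25(1-IN^{5/2}),\qquad
\mathrm dx=\Bigl(\frac{3x}{2N}-\frac1{\ga N^2}\Bigr)\dd N .
\]
Moreover,
\begin{gather*}
f_1+2N^{-2}f_0=-\tfrac34N^{-3/2}n(24+17N-5N^2)=-\tfrac3{20}N^{-3/2}(D-E),\\
f_2-f_0'-3f_0/N=\tfrac38N^{-1/2}D .
\end{gather*}
Hence
\[
\oint\vartheta=\tfrac3{20}\ga\oint yN^{-3/2}\bigl[E-D+(1-IN^{5/2})D\bigr]\dd N
=\tfrac3{40}\ga\oint y\,\psi\dd s .
\]
Since $\dot N=\ga N^2y$, the variable $s$ increases on the arc $y=\sqrt F$ and decreases on
the arc $y=-\sqrt F$. So $\oint\vartheta=\frac3{20}\ga M$, and the lemma follows. \qed

\end{document}
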